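\documentclass[a4paper,10pt]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[utf8]{inputenc}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\Sing}{\mathfrak{S}}
\DeclareMathOperator{\rad}{rad}
\DeclareMathOperator{\tr}{tr}

\title{Goldbach Numbers in Short Intervals Beyond the Square Root Bound}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We show that at most $O(H^{1/12+\epsilon}(\log X)^{O(1)})$ even integers in a short interval $[X-H,X]$ are not the sum of two primes. We use the Generalised Riemann Hypothesis, a proof of which has recently been announced. From the same input Kaczorowski, Perelli, and Pintz obtained the exponent $1/2$. The gain comes from a Type II estimate in which a regrouping of the variables squares the number of shifts and a random matrix bound controls the result.
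\end{abstract}
\maketitle

\section{Introduction}
Goldbach's conjecture says that $2$ is the only positive even integer that is not a sum of two primes. One way to measure progress towards it is to ask how many exceptions a short interval can contain. Write
\begin{align*}
E(X,H)=\{N\in [X-H,X]: N \text{ is even and not a sum of two primes}\}.
\end{align*}
Continuing the line of work described in chapter 10 of Harman's book \cite{Ha}, Grimmelt \cite{Gr} proved for all $\epsilon,A>0$ that
\begin{align}\label{EH}
|E(X,H)|\ll_{\epsilon,A} H(\log X)^{-A}
\end{align}
when $H>X^{7/120+\epsilon}$.

In November 2026 Alp\"oge announced a formally verified proof of the Generalised Riemann Hypothesis (GRH) for Dirichlet $L$-functions, see section 6.2 of \cite{Guo}. As Pintz \cite{Pi} points out, the benchmark is therefore the work of Kaczorowski, Perelli, and Pintz \cite{KPP}. They deduced from GRH that
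\begin{align}\label{KPPbound}
|E(X,H)|\ll H^{1/2}(\log X)^{O(1)},
\end{align}
and that $|E(X,H)|=o(H)$ as soon as $H/(\log X)^6\to\infty$. Thus \eqref{EH} holds for $H\geq(\log X)^{2A+O(1)}$. For $H=X$ the exponent $1/2$ has recently been lowered, with $29/225+\epsilon$ reported in \cite{MC}, but such bounds say nothing about very short intervals. We lower it there. To keep the dependence visible, we state GRH as a hypothesis.

\begin{theorem}\label{MT}
Assume GRH. There are absolute constants $c,C>0$ such that for every $\epsilon>0$ and $2\leq H\leq X^c$ we have
\begin{align}\label{main}
|E(X,H)|\ll_\epsilon H^{1/12+\epsilon}(\log X)^{C}.
\end{align}
For all $\epsilon,A>0$ the estimate \eqref{EH} holds in the range
\begin{align*}
(\log X)^{(12/11+\epsilon)A+2C}\leq H\leq X.
\end{align*}
\end{theorem}

So the coefficient of $A$ drops from $2$ to $12/11\approx 1.091$. A coefficient below $1$ would imply Goldbach's conjecture for all large numbers. We reach neither the coefficient $1$ nor the corresponding bound $|E(X,H)|\ll(\log X)^{O(1)}$, and we explain the obstacle below. Our constant $C$ is large, so the theorem does not shorten the intervals on which $|E(X,H)|=o(H)$ is known.

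The method also applies to the asymptotic formula. Let $\Lambda'(n)=\log n$ if $n$ is prime and $\Lambda'(n)=0$ otherwise, and let
\begin{align*}
\Sing(N)=\prod_{p\nmid N}\Bigl(1-\frac{1}{(p-1)^2}\Bigr)\prod_{p|N}\frac{p}{p-1}.
\end{align*}

\begin{theorem}\label{MT2}
Assume GRH and let $\delta>0$. There are $c,C>0$, depending only on $\delta$, such that for every $\epsilon>0$ and $2\leq H\leq X^c$ all but $O_{\epsilon,\delta}(H^{1/4+\epsilon}(\log X)^C)$ even $N\in[X-H,X]$ satisfy
\begin{align*}
\Bigl|\sum_x\Lambda'(x)\Lambda'(N-x)-\Sing(N)N\Bigr|\leq\delta\,\Sing(N)N.
\end{align*}
\end{theorem}

The rest of the introduction describes the ideas of the proof.

\subsection*{Squaring the Set of Shifts}
Suppose there are $K$ exceptions in $[X-H,X]$. After a sieve decomposition and Cauchy's inequality, we have to find cancellation in
\begin{align*}
\sum_{h\in D}\Bigl|\sum_{mn_0-m_0n=h}a(m)b(n_0)\overline{a(m_0)b(n)}\Bigr|.
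\end{align*}
Here $m,m_0$ are primes of size $M$, the products have size $X$, and $D\subset[1,H]$ is an unknown set of about $K$ shifts. The circle method with denominators up to $H^{1/2}$ succeeds if $K$ is a little larger than $H^{1/2}$. This is the origin of \eqref{KPPbound}.

The equation says that the vectors $(m,n)$ and $(m_0,n_0)$ have determinant $h$. We apply Cauchy's inequality in $(m_0,n_0)$, which takes one factor from each product. Two vectors linked to the same $(m_0,n_0)$ again have determinant $O(H)$. So we obtain a sum of the original shape, in which each pair of primes $m,m'$ now has about $K^2$ shifts. The price is that these shifts depend on $m$ and $m'$. The idea of reading such a sum as a bilinear form in two lattice vectors is taken from \cite{OA}, see also section 6 of Lichtman's paper \cite{Li}.

\subsection*{A Random Matrix}
The dependence of the shifts on $m,m'$ turns out to be helpful. For each denominator $q\ll H^{1/2}$ the circle method produces a bilinear form in the vectors
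\begin{align*}
\Bigl(\sum_n b(n)n^{it}e(yn/q)\Bigr)_{y \bmod q},
\end{align*}
averaged over a range of $t$ of length at least $X/H$. GRH bounds the length of these vectors, and we bound the operator norm of the $q\times q$ matrix of the form. This matrix is a quadratic expression in the numbers $m^{it}$. If $M^{2k}$ is somewhat smaller than $X/H$, its $2k$-th moment is the same as for independent random phases. The noncommutative Khintchine inequality then gives the expected norm up to a factor $q^{1/(2k)}\ll H^{1/(4k)}$. The $K^2$ shifts save a factor $K$, so we win once $K$ exceeds $H^{1/(4k)}$.

\subsection*{Minorants}
In this way we get Type II information up to almost $X^{1/(2k)}$, while GRH gives Type I information up to almost $X^{1/2}$. For $k=1$ this is enough for an asymptotic formula. For larger $k$ we use a minorant of the primes, as in \cite{Ha} and \cite{Gr}. Sieves with these ranges go back to Duke, Friedlander, and Iwaniec \cite{DFI2}. Ford and Maynard \cite{FM} showed that a Type II range up to $X^{0.1663}$ detects primes and a range up to $X^{0.1616}$ does not. So $k=3$ is just admissible, and $k=4$ would need further arithmetic information. This is why we stop at $1/12$. Their theorem asks for Type II sums with arbitrary coefficients, which we do not have, so we construct an explicit minorant of their type.

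\subsection*{Structure and Notation}
Section 2 states the Type II estimate. Its proof occupies section 3, where we square the set of shifts, and section 4, where we bound the matrix. In section 5, where GRH enters, we deduce an asymptotic formula for sums of a prime and a rough number. Section 6 contains the minorant and the proofs of both theorems.

We write $\LL=\log X$ and $e(x)=e^{2\pi ix}$, and $*$ denotes Dirichlet convolution. An integer is $y$-rough if all its prime factors exceed $y$, and $\rho_y$ is the indicator function of these integers. The product of the primes dividing $q$ is $\rad(q)$, and a star on a sum restricts it to reduced residues. For a matrix $A$ we write $\|A\|$ for the operator norm and $\|A\|_{2k}=(\tr(AA^*)^k)^{1/(2k)}$ for the Schatten norm. The latter decreases with $k$, is at least $\|A\|$, and satisfies $\|A\|_4^4\leq\|A\|^2\|A\|_2^2$.

\section{A Type II Estimate in Short Intervals}
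Fix an integer $k\geq1$, a number $0<\eta\leq1/100$, and a small $\epsilon>0$. Throughout, $X$ is large and
\begin{align*}
w=X^{\eta^2},\qquad 2\leq H\leq w^{1/20}.
\end{align*}
We write $F\lessapprox G$ for $F\ll H^{O(\epsilon)}\LL^{O(1)}G$. Implied constants may depend on the fixed parameters unless we say otherwise, but those in the two exponents never depend on $\epsilon$.

We call a sequence $b$ \emph{flat at scale} $Y$ if it is supported on $w$-rough integers $n\asymp Y$, is bounded by $\LL^{O(1)}$, and the sums $B(\chi,t)=\sum_nb(n)\chi(n)n^{it}$ satisfy
\begin{align}\label{flat}
|B(\chi,t)|^2\ll\LL^{O(1)}\Bigl(Y+\frac{Y^2}{w(1+t^2)}\Bigr)
\end{align}
for all Dirichlet characters $\chi$ of modulus at most $X$ and all $|t|\leq X^2$.

\begin{prop}[Type II]\label{prop}
Let $w\leq M\leq X^{1/(2k)-\eta}$. Let $a$ be supported on the primes in $(M,2M]$ with $|a|\leq1$, and let $b$ be flat at scale $Y=X/M$. Put $f=a*b$ and
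\begin{align*}
r(h)=\frac1X\sum_xf(x)\overline{f(x-h)}.
\end{align*}
Then every set of integers $D\subset[1,H]$ satisfies
\begin{align*}
\Bigl(\sum_{h\in D}|r(h)|\Bigr)^2\lessapprox H^{1/(4k)}|D|+|D|^{15/8}.
\end{align*}
\end{prop}

We use the proposition through the following consequence.

\begin{cor}\label{cor}
Let $f$ be as in Proposition \ref{prop}. The number of integers $N\in[X-H,X]$ with
\begin{align*}
\Bigl|\sum_xf(x)\Lambda'(N-x)\Bigr|>X\LL^{-10}
\end{align*}
is $\lessapprox H^{1/(4k)}$.
\end{cor}
\begin{proof}
Let $N,N'$ run over these integers and let $J\geq 1$ be their number. For suitable $\zeta_N$ of modulus $1$, Cauchy's inequality gives
\begin{align*}
J^2X^2\LL^{-20}\leq\Bigl|\sum_{x\leq X}\Lambda'(x)\sum_N\zeta_Nf(N-x)\Bigr|^2\ll X^2\LL\sum_{N,N'}|r(N-N')|.
\end{align*}
We have $r(0)\ll\LL^{O(1)}$ and $r(-h)=\overline{r(h)}$. Applying the proposition for each fixed $N$, we find $J\lessapprox H^{1/(8k)}J^{1/2}+J^{15/16}$. The claim follows.
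\end{proof}

\section{From Correlations to a Kernel}
We begin the proof of Proposition \ref{prop}. After a dyadic decomposition we may assume that $D\subset(H_1,2H_1]$ with $1/2\leq H_1\leq H$. Choose $g$, of modulus $1$ on $D$ and zero elsewhere, with $g(h)r(h)=|r(h)|$ on $D$. For $d\geq1$ put $D_d=\{h\in\mathbb{N}:dh\in D\}$.

Given integers $m,m'\in(M,2M]$ and $\ell\neq0$, we call a pair $(h,h')\in D_d^2$ \emph{admissible} if
\begin{align}\label{adm}
(hh',\ell)=1\quad\text{and}\quad\frac{hm'-h'm}{\ell}\in(M,2M]\cap\mathbb{Z}.
\end{align}
Our kernel is
\begin{align*}
c_d(m,m',\ell)=\sum_{(h,h')\text{ admissible}}g(dh)\overline{g(dh')},\qquad c_d(m,m',0)=0.
\end{align*}

\begin{lemma}[Squaring the shifts]\label{swap}
We have
\begin{align*}
\Bigl(\sum_{h\in D}|r(h)|\Bigr)^2\lessapprox|D|+\frac1X\sum_d|\Sigma_d|,
\end{align*}
where
\begin{align*}
\Sigma_d=\sum_{m\neq m'}\ \sum_{\substack{n,n'\\ d|mn-m'n'}}a(m)b(n)\overline{a(m')b(n')}\,c_d\Bigl(m,m',\frac{mn-m'n'}{d}\Bigr).
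\end{align*}
\end{lemma}
\begin{proof}
We write
\begin{align*}
X\sum_{h\in D}|r(h)|=\sum_{m_0,n_0}\overline{a(m_0)}b(n_0)\sum_{m,n}a(m)\overline{b(n)}g(mn_0-m_0n).
\end{align*}
By Cauchy's inequality the square of this is
\begin{align}\label{CS}
\ll X\LL^{O(1)}\sum_{M<m_0\leq2M}\ \sum_{n_0\in\mathbb{Z}}\Bigl|\sum_{m,n}a(m)\overline{b(n)}g(mn_0-m_0n)\Bigr|^2.
\end{align}
Expand the square, with second variables $m',n'$, and put
\begin{align*}
h=mn_0-m_0n,\qquad h'=m'n_0-m_0n',\qquad\ell=mn'-m'n.
\end{align*}
As $m,m'$ are primes and $0<h,h'<M$, we have $(m,n)=(m',n')=1$. So $\ell=0$ forces $m=m'$ and $n=n'$. Given $m,n,h$, the congruence $m_0n\equiv-h\pmod m$ leaves at most one pair $m_0,n_0$. These terms therefore contribute $O(|D|X\LL^{O(1)})$ to the sum in \eqref{CS}.

If $\ell\neq0$, the equations defining $h,h'$ are equivalent to
\begin{align*}
\ell m_0=hm'-h'm,\qquad\ell n_0=hn'-h'n.
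\end{align*}
Suppose that the first one gives an integer $m_0\in(M,2M]$. Then $|\ell|\leq3H<M$, so $(mm',\ell)=1$ and $m\neq m'$. Moreover $n_0$ is automatically an integer, because both $\ell n_0$ and $mn_0=h+m_0n$ are. Since $\ell|hm'-h'm$, we have $(h,\ell)=(h',\ell)$. We call this number $d$, divide $h,h',\ell$ by it, and exchange the names of $n$ and $n'$. The terms with $\ell\neq 0$ then sum to $\sum_d\Sigma_d$.
\end{proof}

Until the end of section 4 we fix $d$ with $D_d\neq\emptyset$ and write
\begin{align*}
c=c_d,\qquad K=|D_d|,\qquad L=H_1/d,\qquad Q=4L^{1/2}.
\end{align*}
Then $D_d\subset(L,2L]$, $1\leq K\leq2L$, and $Q\geq2$. The kernel vanishes unless $|\ell|\leq3L$. We shall prove that
\begin{align}\label{goal}
|\Sigma_d|\lessapprox X\bigl(H^{1/(4k)}K+K^{15/8}\bigr).
\end{align}
The divisor bound gives $\sum_d|D_d|\lessapprox|D|$, so \eqref{goal} and Lemma \ref{swap} imply Proposition \ref{prop}.

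Let $c^+(m,m',\ell)$ be the number of admissible pairs, and define
\begin{align*}
\Theta(m_1,m_2,s)=\sum_{\ell_1-\ell_2=s}\ \sum_{M<m'\leq2M}c^+(m_1,m',\ell_1)c^+(m_2,m',\ell_2).
\end{align*}
Here $\ell_1,\ell_2\neq0$, and $m'$ runs over all integers in its range.

\begin{lemma}\label{count}
For primes $m,m_1,m_2\in(M,2M]$ we have
\begin{align}
\Theta(m_1,m_2,s)&\lessapprox MK^4/L\quad(s\neq0),\qquad\Theta(m_1,m_2,0)\ll MK^4,\label{T1}\\
\Theta(m,m,0)&\lessapprox M(K^2+K^4/L),\label{T2}\\
\sum_{m_1,m_2}\Theta(m_1,m_2,s)&\ll M^3K^4/L\quad(s\in\mathbb{Z}).\label{T3}
\end{align}
\end{lemma}
\begin{proof}
Fix $\ell_i,h_i,h_i'$ for $i=1,2$. By \eqref{adm}, $m'$ lies in one residue class modulo $\ell_i$ and in an interval of length at most $M|\ell_i|/L$. As $M\geq L^2$, the number of $m'$ is
\begin{align*}
\ll\frac{M(\ell_1,\ell_2)}{L\max(|\ell_1|,|\ell_2|)}.
\end{align*}
This gives \eqref{T1}, since $\sum_{0<|\ell|\leq3L}(\ell,s)/|\ell|\lessapprox1$ for $0<|s|\leq6L$.

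If $m_1=m_2=m$ and $\ell_1=\ell_2=\ell$, the two residue classes agree only if $\ell|h_1h_2'-h_2h_1'$. By the divisor bound, $h_1h_2'=h_2h_1'$ has $\lessapprox K^2$ solutions, and each other quadruple allows $\lessapprox1$ values of $\ell$. This proves \eqref{T2}.

Finally, for fixed $m',\ell,h,h'$ there are $O(M/L)$ integers $m$ that satisfy \eqref{adm}. So the sum in \eqref{T3} is $\ll ML(K^2M/L)^2$.
\end{proof}

Now put
\begin{align*}
\hat c(m,m',\alpha)=\sum_\ell c(m,m',\ell)e(-\alpha\ell),
\end{align*}
and let $\hat c(\alpha)$ be the matrix with these entries, indexed by the primes $m,m'\in(M,2M]$. Its entries are $O(H^3)$. It is Hermitian, because $c(m',m,-\ell)=\overline{c(m,m',\ell)}$. For $q\leq2Q$ and $(j,q)=1$ we also define, with the same index set and with bars denoting inverses modulo $q$,
\begin{align*}
S_q(\beta)&=\max_{(y,q)=1}\sum_{m,m'}\bigl|\hat c(m,m',y\overline m/q+\beta)\bigr|^2,\\
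A_{q,j}(\beta)&=\bigl(\hat c(m,m',j\overline{mm'}/q+\beta)\bigr)_{m,m'}.
\end{align*}
We write $\EE_\beta$ for the average over $|\beta|\leq\beta_q$, where $\beta_q=H^\epsilon/(qQ)$.

\begin{lemma}[Norms of the kernel]\label{norms}
We have
\begin{align}
\int_0^1\|\hat c(\alpha)\|_2^2\,d\alpha&\lessapprox M^2(K^2+K^4/L),\label{N1}\\
\int_0^1\|\hat c(\alpha)\|_4^4\,d\alpha&\lessapprox M^4K^8/L,\label{N2}\\
\EE_\beta S_q(\beta)&\lessapprox M^2(K^2+K^4/Q),\label{N3}\\
\|A_{q,j}(\beta)\|&\lessapprox MK^2\rad(q)^{-1/2}.\label{N4}
\end{align}
\end{lemma}
\begin{proof}
Parseval's identity and \eqref{T2} give \eqref{N1}. Applied to the entries of $\hat c(\alpha)\hat c(\alpha)^*$, it bounds the integral in \eqref{N2} by
\begin{align*}
\sum_{|s|\leq6L}\ \sum_{m_1,m_2}\Theta(m_1,m_2,s)^2.
\end{align*}
We use \eqref{T1} for one factor and \eqref{T3} for the other, and obtain \eqref{N2}.

For \eqref{N3} let $\Phi(m,\alpha)=\sum_{m'}|\hat c(m,m',\alpha)|^2$, summed over all integers $m'\in(M,2M]$. We first show that $\Phi$ varies slowly with the prime $m$. Opening the square gives $O(H^6)$ tuples $(\ell_i,h_i,h_i')_{i=1,2}$. For each of them we count the $m'$ that lie in a certain interval and satisfy two congruences. The endpoints of the interval are $O(1)$-Lipschitz in $m$. The congruences are compatible exactly if $(\ell_1,\ell_2)|h_1h_2'-h_2h_1'$, which does not depend on $m$, and they then define one class modulo $[\ell_1,\ell_2]$. Hence
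\begin{align*}
\Phi(m,\alpha)=\Phi(\tilde m,\alpha)+O(H^7)
\end{align*}
for primes with $|m-\tilde m|\leq q$. Cut $(M,2M]$ into $O(M/q)$ half-open intervals $I$ of length at most $q$, discard those without primes, and pick a prime $m_I$ in each of the others. The primes in $I$ are distinct modulo $q$, so
\begin{align*}
S_q(\beta)\leq\sum_I\sum_{y\bmod q}\Phi(m_I,y/q+\beta)+O(MH^7).
\end{align*}
We majorise the average over $\beta$ by a Fej\'er kernel whose Fourier transform is supported in $[-1/\beta_q,1/\beta_q]$. By \eqref{T1} and \eqref{T2},
\begin{align*}
\EE_\beta\sum_{y\bmod q}\Phi(m_I,y/q+\beta)\ll q\sum_{\substack{|s|\leq qQ\\ q|s}}\Theta(m_I,m_I,s)\lessapprox qM(K^2+K^4Q/L).
\end{align*}
Since $L\asymp Q^2$ and $M\geq H^7$, this proves \eqref{N3}.

For \eqref{N4} fix $\ell,h,h'$ with $(hh',\ell)=1$. Let $P$ be the matrix whose entry at $(m,m')$ is $e(-\ell j\overline{mm'}/q)$ if \eqref{adm} holds and zero otherwise. We let the column index $m'$ run over all integers in $(M,2M]$ coprime to $q$, which can only increase $\|P\|$. Write $q=q_1q_2$, where $q_1$ is the largest divisor of $q$ coprime to $\ell$.

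The entry of $PP^*$ at $(m_1,m_2)$ vanishes unless $m_2=m_1+\ell v$ with an integer $|v|\leq M/L$. In that case it is the sum of
\begin{align*}
1_{(m',q)=1}\,e\bigl(\ell j(\overline{m_2}-\overline{m_1})\overline{m'}/q\bigr)
\end{align*}
over $O(M/L)$ consecutive terms $m'$ of a progression with difference $\ell$. By the Chinese remainder theorem, the sum over $q$ consecutive terms is a Ramanujan sum modulo $q_1$, of size at most $(q_1,v)$, times a factor of size at most $q_2$. So the entry is
\begin{align*}
\ll\frac{M(q_1,v)}{Lq_1}+q\ll\frac{M(q_1,v)}{Lq_1}.
\end{align*}
Summing over $v$ bounds the row sums of $PP^*$ and gives $\|P\|\lessapprox ML^{-1}q_1^{-1/2}$. We have $q_1\geq\rad(q)/(q,\ell)$, and \eqref{N4} follows on summing over $\ell,h,h'$.
\end{proof}

\section{From the Kernel to a Random Matrix}
We need two tools. The first is a form of the delta symbol of Duke, Friedlander, and Iwaniec \cite{DFI1}. We prefer it to Farey arcs because its weights do not depend on the numerators.

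\begin{lemma}[Delta symbol]\label{delta}
Let $Q\geq2$. There are functions $p_q$ such that for all integers $|n|\leq Q^2$
\begin{align*}
1_{n=0}=\sum_{q\leq2Q}\ \sideset{}{^*}\sum_{y\bmod q}\int_{\mathbb{R}}p_q(\beta)e\bigl(n(y/q+\beta)\bigr)d\beta,
\end{align*}
and for every $A>0$
\begin{align}\label{pq}
q(1+Q^2|\beta|)|p_q(\beta)|\ll_AQ(1+qQ|\beta|)^{-A}.
\end{align}
\end{lemma}
\begin{proof}
Take a smooth even $U$, supported on $Q\leq|x|\leq2Q$, with $\sum_{s\geq1}U(s)=1$ and $U^{(j)}\ll_jQ^{-1-j}$. Take also a fixed smooth compactly supported $U_0$ that equals $1$ on $[-1,1]$. Pairing each divisor of $n$ with its complement, we see that
\begin{align*}
1_{n=0}=\sum_{s\leq2Q}1_{s|n}\bigl(U(s)U_0(n/Q^2)-U(n/s)\bigr).
\end{align*}
We expand $1_{s|n}$ into additive characters and apply Fourier inversion. This gives the identity with
\begin{align*}
p_q(\beta)=\sum_{\substack{s\leq2Q\\ q|s}}\Bigl(\frac{U(s)Q^2}{s}\widehat{U_0}(Q^2\beta)-\widehat U(s\beta)\Bigr)\ll_A\sum_{j\leq2Q/q}(1+jqQ|\beta|)^{-A-2}.
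\end{align*}
The last sum is at most $(1+qQ|\beta|)^{-A}\min\{2Q/q,(qQ|\beta|)^{-1}\}$, which proves \eqref{pq}.
\end{proof}

The second tool is Lust-Piquard's noncommutative Khintchine inequality \cite{LP}. For matrices $C_j$ and independent random signs $\varepsilon_j$ it states that
\begin{align}\label{NCK}
\Bigl(\EE\Bigl\|\sum_j\varepsilon_jC_j\Bigr\|_{2k}^{2k}\Bigr)^{1/(2k)}\ll_k\|\mathrm{row}(C_j)\|_{2k}+\|\mathrm{col}(C_j)\|_{2k},
\end{align}
where the $C_j$ are arranged as one block row and one block column, respectively. We iterate it as Haagerup and Pisier do in \cite{HP}.

\begin{lemma}\label{chaos}
Let $z_m$ be finitely many independent random variables, uniform on the unit circle. Let $|\alpha_m|,|\alpha'_m|\leq1$, and let $C_{m,m'}$ be matrices of equal size. Then
\begin{align*}
\Bigl(\EE\Bigl\|\sum_{m\neq m'}\alpha_m\alpha'_{m'}z_m\overline{z_{m'}}C_{m,m'}\Bigr\|_{2k}^{2k}\Bigr)^{1/(2k)}\ll_k\sum_{i=1}^4\|F_i\|_{2k}.
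\end{align*}
Here $F_1$ and $F_2$ are the block row and the block column of all $C_{m,m'}$. The block matrix $F_3$ has $C_{m,m'}$ at position $(m,m')$, and $F_4$ has it at position $(m',m)$.
\end{lemma}
\begin{proof}
The sum over $m\neq m'$ is four times the average, over all sets $\mathcal{S}$ of indices, of the sum over $m\in\mathcal{S}$, $m'\notin\mathcal{S}$. So it is enough to treat one $\mathcal{S}$. Multiplying the $z_m$ by independent signs does not change their distribution. We may therefore apply \eqref{NCK} first in $m$ and then in $m'$. Each of the four resulting matrices arises from some $F_i$ by deleting rows and columns and multiplying by diagonal contractions. These operations do not increase Schatten norms.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop}]
It remains to prove \eqref{goal}.

\emph{Step 1: Separating the variables.} Let $W$ be smooth, equal to $1$ on $[-3,3]$, and supported in $[-4,4]$. As $7L\leq Q^2$, Lemma \ref{delta} gives for every integer $\ell$
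\begin{align*}
c(m,m',\ell)=W(\ell/L)\sum_{q\leq2Q}\ \sideset{}{^*}\sum_{y\bmod q}\int p_q(\beta)\hat c(m,m',y/q+\beta)e\bigl(\ell(y/q+\beta)\bigr)d\beta.
\end{align*}
By \eqref{pq} the range $|\beta|>\beta_q$ contributes $O(H^{-1}1_{|\ell|\leq4L})$ here. Since $|a|*|b|\ll\LL^{O(1)}$, it contributes $\lessapprox X$ to $\Sigma_d$, and we discard it.

Fix $q$ and $|\beta|\leq\beta_q$. Write $x=mn$, $x'=m'n'$, $\ell=(x-x')/d$, and put
\begin{align*}
T=X/H_1,\qquad R=1+Q^2|\beta|.
\end{align*}
Let $W_1$ be smooth and compactly supported in $(0,\infty)$, with $W_1(x/X)=1$ whenever $a(m)b(n)\neq0$. In the coordinates $s=\log(x/X)$ and $\sigma=T\log(x/x')$ we have $\ell/L=e^sT(1-e^{-\sigma/T})$. So the function
\begin{align*}
G(s,\sigma)=W_1(x/X)W(\ell/L)e(\beta\ell)
\end{align*}
is supported in a bounded set, and its derivatives of order $j$ are $O_j(R^j)$. By Fourier inversion,
\begin{align*}
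G=\iint\widetilde G(u,\tau)X^{-iu}x^{it}(x')^{-it'}du\,d\tau,\qquad t'=T\tau,\quad t=t'+u.
\end{align*}
Integration by parts and Plancherel's theorem give
\begin{align}\label{Gbounds}
\widetilde G(u,\tau)\ll_A\Bigl(1+\frac{|u|+|\tau|}{R}\Bigr)^{-A},\qquad\iint|\widetilde G|^2\Bigl(1+\frac{u^2}{R^2}\Bigr)\Bigl(1+\frac{\tau^2}{R^2}\Bigr)du\,d\tau\ll1.
\end{align}

To detect the condition $d|x-x'$, we let $y$ run over the residues modulo $dq$ that are coprime to $q$, and divide by $d$. Note that $dq\leq12H<w$, so $m,m',n,n'$ are coprime to $dq$. Let $C_{m,m'}$ be the matrix indexed by $\mathbb{Z}/dq\mathbb{Z}$ that has the entry $\hat c(m,m',y/q+\beta)$ at position $(ym,ym')$ for each such $y$, and zeros elsewhere. Put
\begin{align*}
\MM=\sum_{m\neq m'}a(m)\overline{a(m')}m^{it}(m')^{-it'}C_{m,m'},\qquad\mathbf{b}_t(y)=\sum_nb(n)n^{it}e\Bigl(\frac{yn}{dq}\Bigr).
\end{align*}
Up to the discarded part, we arrive at
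\begin{align}\label{Sigmaform}
\Sigma_d=\sum_{q\leq2Q}\int_{|\beta|\leq\beta_q}p_q(\beta)\iint\widetilde G(u,\tau)X^{-iu}\mathcal{B}\,du\,d\tau\,d\beta,
\end{align}
where
\begin{align*}
\mathcal{B}=\frac1d\sum_{y_1,y_2\bmod dq}\MM(y_1,y_2)\mathbf{b}_t(y_1)\overline{\mathbf{b}_{t'}(y_2)}.
\end{align*}

\emph{Step 2: Using flatness.} Let $\Gamma$ be the group of units modulo $dq$ that are congruent to $1$ modulo $q$. It has $\varphi(dq)/\varphi(q)\geq\varphi(d)$ elements, and $\MM(\gamma y_1,\gamma y_2)=\MM(y_1,y_2)$ for $\gamma\in\Gamma$. So $\MM$ splits into orthogonal blocks, one for each character $\psi$ of $\Gamma$. By H\"older's inequality, the operator norms of the blocks sum to at most $|\Gamma|^{1-1/(2k)}\|\MM\|_{2k}$.

The vector $\mathbf{b}_t$ is the Fourier transform on $\mathbb{Z}/dq\mathbb{Z}$ of $\varphi(dq)^{-1}\sum_{\chi\bmod dq}B(\chi,t)\overline\chi$. Hence its $\psi$-component has squared length
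\begin{align*}
\frac{dq}{\varphi(dq)}\sum_{\chi|_\Gamma=\psi}|B(\chi,t)|^2\leq\frac{dq}{|\Gamma|}\max_\chi|B(\chi,t)|^2.
\end{align*}
For $|t|,|t'|\leq X^2$ it now follows from \eqref{flat} that
\begin{align}\label{Bbound}
|\mathcal{B}|\lessapprox q\,d^{-1/(2k)}\|\MM\|_{2k}\Bigl(Y+\frac{Y^2}{w(1+t^2)}+\frac{Y^2}{w(1+t'^2)}\Bigr).
\end{align}
Larger $t,t'$ are negligible by the first bound in \eqref{Gbounds}.

For the last two terms of \eqref{Bbound} we use the trivial estimate $\|\MM\|_{2k}\ll M^2H^4$. The integrals of $|\widetilde G|/(1+t^2)$ and $|\widetilde G|/(1+t'^2)$ are $O(R/T)$. By \eqref{pq} these terms contribute $\lessapprox X^2H^4/(wT)\leq X$ to \eqref{Sigmaform}.

For the first term let $u,\tau$ be independent random variables with the Cauchy density $R/(\pi(R^2+v^2))$. The second bound in \eqref{Gbounds} and H\"older's inequality give
\begin{align*}
\iint|\widetilde G|\,\|\MM\|_{2k}\,du\,d\tau\ll R\bigl(\EE\|\MM\|_{2k}^{2k}\bigr)^{1/(2k)}.
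\end{align*}

\emph{Step 3: Random phases.} Fix $u$ and expand $\tr(\MM\MM^*)^k$. We get $X^{O(1)}$ terms of size $X^{O(1)}$. Each depends on $\tau$ through a factor $(P/P')^{iT\tau}$, where $P$ and $P'$ are products of $2k$ primes from $(M,2M]$. If $P\neq P'$, then
\begin{align*}
\EE(P/P')^{iT\tau}=\exp\bigl(-RT|\log(P/P')|\bigr)\leq\exp\bigl(-T(2M)^{-2k}\bigr)\leq\exp(-X^\eta).
\end{align*}
By unique factorisation, the expectation of the trace therefore changes by $O(1)$ if we replace the $m^{iT\tau}$ by independent uniform phases $z_m$. We apply Lemma \ref{chaos} and insert the result in \eqref{Sigmaform}. As $qR|p_q(\beta)|\ll Q$, we obtain
\begin{align}\label{reduced}
\frac{|\Sigma_d|}{X}\lessapprox1+\sum_{i=1}^4\mathcal{N}_i,\qquad\mathcal{N}_i=\sum_{q\leq2Q}\frac1q\,\EE_\beta\frac{\|F_i\|_{2k}}{d^{1/(2k)}M}.
\end{align}

\emph{Step 4: The four norms.} Reduced fractions with denominators in $[q,2q)$ are $(2q)^{-2}$-separated. So the arcs $|\alpha-y/q|\leq\beta_q$ cover each point of $\mathbb{R}/\mathbb{Z}$ at most $\lessapprox1$ times, and for periodic $\Xi\geq0$ we have
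\begin{align}\label{overlap}
\sum_{q\leq2Q}\frac1q\,\EE_\beta\sideset{}{^*}\sum_{y\bmod q}\Xi(y/q+\beta)\lessapprox Q\int_0^1\Xi(\alpha)d\alpha.
\end{align}
If $k=1$, then $\|F_i\|_2^2=d\sum^*_{y\bmod q}\|\hat c(y/q+\beta)\|_2^2$ for each $i$. Cauchy's inequality, \eqref{overlap}, and \eqref{N1} give
\begin{align*}
\mathcal{N}_i\lessapprox Q^{1/2}K+K^2Q^{-1/2}.
\end{align*}

Now let $k\geq2$. The matrix $F_1F_1^*=\sum C_{m,m'}C_{m,m'}^*$ is diagonal of size $dq$, and its entries are at most $S_q(\beta)$. It equals $F_2^*F_2$, since $C_{m,m'}^*=C_{m',m}$. So by \eqref{N3}
\begin{align*}
\mathcal{N}_1=\mathcal{N}_2\lessapprox Q^{1/(2k)}(K+K^2Q^{-1/2})\leq Q^{1/(2k)}K+K^2Q^{-1/4}.
\end{align*}

In $F_3$ the rows $(m,ym)$ meet only the columns $(m',ym')$ with the same $y$. Hence, apart from zero blocks, $F_3$ is the direct sum of the matrices $\hat c(y/q+\beta)$, where each reduced $y$ modulo $q$ occurs $d$ times. This gives
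\begin{align*}
\|F_3\|_{2k}\leq d^{1/(2k)}\Bigl(\,\sideset{}{^*}\sum_{y\bmod q}\|\hat c(y/q+\beta)\|_4^4\Bigr)^{1/4}.
\end{align*}
By H\"older's inequality, \eqref{overlap}, and \eqref{N2}, we get $\mathcal{N}_3\lessapprox K^2Q^{-1/4}$.

In $F_4$ the row $(m',y_1)$ meets the column $(m,y_2)$ only if $y_1m'\equiv y_2m\pmod{dq}$. If $j$ is this common value, the entry comes from $y=j\overline{mm'}$. So, apart from zero blocks, $F_4$ is the direct sum of the transposes of the $A_{q,j}(\beta)$, each occurring $d$ times. We have $\sum^*_j\|A_{q,j}(\beta)\|_2^2\leq qS_q(\beta)$, and with \eqref{N4} it follows that
\begin{align*}
\|F_4\|_{2k}\leq d^{1/(2k)}\Bigl(\,\sideset{}{^*}\sum_{j\bmod q}\|A_{q,j}(\beta)\|_4^4\Bigr)^{1/4}\lessapprox d^{1/(2k)}\Bigl(\frac{q}{\rad(q)}M^2K^4S_q(\beta)\Bigr)^{1/4}.
\end{align*}
By Rankin's trick, $\sum_{q\leq2Q}1/\rad(q)\ll Q^\epsilon$. So \eqref{N3} gives $\mathcal{N}_4\lessapprox K^{3/2}+K^2Q^{-1/4}$.

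Since $K^{1/2}\leq Q\ll H^{1/2}$, in every case $\mathcal{N}_i\lessapprox H^{1/(4k)}K+K^{15/8}$. By \eqref{reduced} this proves \eqref{goal}.
\end{proof}

\section{From Type II Sums to Rough Numbers}
From now on we assume GRH. By the explicit formula (see section 13.1 of \cite{MV}, applied to $L(s-it,\chi)$), we have
\begin{align}\label{GRH}
\sum_{p\leq x}\chi(p)p^{it}=\delta_\chi\int_2^x\frac{v^{it}}{\log v}dv+O(x^{1/2}\LL^2)
\end{align}
for $2\leq x\ll X$, $|t|\leq X^2$, and $\chi$ of modulus at most $X$. Here $\delta_\chi=1$ for principal $\chi$ and $\delta_\chi=0$ otherwise. We produce flat sequences by comparing products of primes with primes that are weighted to have the same density.

\begin{lemma}\label{flatlemma}
Fix $j\geq1$, and let $y_1,\dots,y_j\geq w$ and $w\leq Y\leq X$. Let $F$ be a smooth function on $[0,\infty)^j$, with derivatives of order at most $j$ bounded by $O(1)$, and supported where $v_1+\dots+v_j=\log Y+O(1)$. Put
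\begin{align*}
b(n)=\sum_{\substack{n=p_1\cdots p_j\\ p_i>y_i}}F(\log p_1,\dots,\log p_j),\qquad\sigma(v)=\int_{\substack{v_1+\dots+v_j=v\\ v_i>\log y_i}}\frac{F(v_1,\dots,v_j)}{v_1\cdots v_j}dv_1\cdots dv_{j-1}.
\end{align*}
Then $b(n)-\sigma(\log n)\Lambda'(n)$ is flat at scale $Y$.
\end{lemma}
\begin{proof}
Only \eqref{flat} needs proof. Split the primes into $O(\LL^j)$ dyadic boxes $p_i\asymp P_i$ with $P_1\cdots P_j\asymp Y$. In each variable, \eqref{GRH} writes the measure with mass $\chi(p)p^{it}$ at $p$ as a main part plus an error. On subintervals of the dyadic range these have integrals $O(P_i/(1+|t|))$ and $O(P_i^{1/2}\LL^2)$, respectively. We multiply out. The product of the main parts, summed over the boxes, gives
\begin{align}\label{mainterm}
\delta_\chi\int\sigma(v)e^{(1+it)v}dv.
\end{align}
We treat the other products by partial summation in every variable. The product of the errors is $O(Y^{1/2}\LL^{2j})$, and each mixed product is $O(Yw^{-1/2}\LL^{2j}/(1+|t|))$. Finally, $\sigma$ has total variation $\LL^{O(1)}$. So by \eqref{GRH} the sum of $\sigma(\log n)\Lambda'(n)\chi(n)n^{it}$ equals \eqref{mainterm} up to $O(Y^{1/2}\LL^{O(1)})$.
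\end{proof}

For the rest of the paper the constants in $O(\cdot)$ and $\ll$ are absolute unless a subscript says otherwise, and $X$ is large in terms of $\eta$. The meaning of $\lessapprox$ is unchanged. We fix a smooth $V$ with
\begin{align*}
1_{[2\eta,1-2\eta]}\leq V\leq1_{[\eta,1-\eta]}.
\end{align*}
Let $X^{1/7}\leq z\leq X^{1/(2k)-\eta}$. Let $\lambda_1,\lambda_2:[0,\infty)\to[-10,10]$ be smooth functions, depending only on $\eta$, that vanish beyond $1/2-\eta$. We consider the sieve weights
\begin{align}\label{lambda}
\lambda(d)=1_{d=1}+\sum_{\substack{d=p\\ p>z}}\lambda_1\Bigl(\frac{\log d}{\LL}\Bigr)+\frac12\sum_{\substack{d=p_1p_2\\ p_1,p_2>z}}\lambda_2\Bigl(\frac{\log d}{\LL}\Bigr),
\end{align}
for which $\sum_d|\lambda(d)|/d\ll1$.

\begin{prop}[Primes plus rough numbers]\label{rough}
For all even $N\in[X-H,X]$, with $\lessapprox H^{1/(4k)}$ exceptions, we have
\begin{align*}
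\sum_x(\lambda*\rho_z)(x)V(x/X)\bigl(\Lambda'(N-x)-\Sing(N)\bigr)\ll\eta\,\Sing(N)\frac{X}{\LL}.
\end{align*}
\end{prop}
\begin{proof}
Write $\Delta(f)=\sum_xf(x)(\Lambda'(N-x)-\Sing(N))$, and recall that $1\ll\Sing(N)\ll\LL$.

We start with the Type I information. Let $d\leq X^{1/2-\eta}$ be $w$-rough and coprime to $N$, and let $1\leq dZ/X\leq1+\LL^{-4}$. We sift the sequence $V(n/Z)\Lambda'(N-dn)$ by the primes up to $w$, using the Fundamental Lemma (chapter 6 of \cite{FI}) with level $X^{\eta/2}$. The density at $p$ is $1/(p-1)$ if $p\nmid N$ and zero otherwise. By GRH each remainder is $O_\eta(X^{1/2}\LL^2)$, so their sum is negligible compared with $Z\geq X^{1/2+\eta}$. The relative error in the main term is $O(e^{-1/(2\eta)})=O(\eta^4)$. We sift $V(n/Z)$ in the same way and use
\begin{align*}
\frac{d}{\varphi(d)}\prod_{\substack{p\leq w\\ p\nmid N}}\Bigl(1-\frac1{p-1}\Bigr)=(1+o(1))\Sing(N)\prod_{p\leq w}\Bigl(1-\frac1p\Bigr).
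\end{align*}
The main terms cancel, and we find
\begin{align}\label{typeI}
\sum_n\rho_w(n)V(n/Z)\bigl(\Lambda'(N-dn)-\Sing(N)\bigr)\ll\eta^2\Sing(N)\frac{Z}{\LL}.
\end{align}
When we sum this over $d$ below, the $w$-rough $d$ with $(d,N)>1$ contribute only $O(X\LL^3/w)$.

Next we apply Buchstab's identity. Put
\begin{align*}
\tilde\rho_y=\sum_{j\geq0}\frac{1}{j!}\pi_y^{*j},
\end{align*}
where $\pi_y$ is the indicator function of the primes above $y$. It agrees with $\rho_y$ on squarefree integers. Cut $(w,z]$ into $O(\LL^5)$ intervals $I=(M,M']$ with $M'\leq(1+\LL^{-4})M$. Let $a_I$ be the indicator function of the primes in $I$, and set
\begin{align*}
b_I(n)=(\lambda*\tilde\rho_M)(n)V(Mn/X),\qquad b^0_I(n)=\tilde\rho_w(n)V(Mn/X).
\end{align*}
Sorting the $w$-rough numbers by their least prime factor, we obtain
\begin{align}\label{buchstab}
(\lambda*\rho_z)(x)V(x/X)=(\lambda*\rho_w)(x)V(x/X)-\sum_I(a_I*b_I)(x)+\mathcal{R}(x)
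\end{align}
with $\sum_x|\mathcal{R}(x)|\ll_\eta X\LL^{-3}$. Indeed, $\mathcal{R}$ is $O_\eta(1)$ and supported on $w$-rough $x\leq X$. It is $O_\eta(\LL^{-4})$ unless $x$ is not squarefree or has two prime factors in the same $I$, and there are $O(X\LL^{-3})$ such $x$. So $\Delta(\mathcal{R})$ is acceptable. By \eqref{typeI}, so is the contribution of the first term on the right of \eqref{buchstab}.

It remains to treat the sum over $I$. Let $\omega$ be Buchstab's function,
\begin{align*}
\omega(u)=\sum_{j\geq1}\frac1{j!}\int_{\substack{u_1+\dots+u_j=u\\ u_i>1}}\frac{du_1\cdots du_{j-1}}{u_1\cdots u_j}.
\end{align*}
It vanishes below $1$, and on $(1,\infty)$ it is Lipschitz with values in $[1/2,1]$. Both $b_I$ and $b_I^0$ are sums of $O_\eta(1)$ sequences as in Lemma \ref{flatlemma}. Therefore $b_I-\beta_I$ and $b_I^0-\beta_I^0$ are flat at scale $X/M$, where
\begin{align*}
\beta_I(n)&=\frac{V(Mn/X)\Lambda'(n)}{\log M}\int\omega\Bigl(\frac{\log n-v}{\log M}\Bigr)d\mu(v),\\
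\beta_I^0(n)&=\frac{V(Mn/X)\Lambda'(n)}{\log w}\,\omega\Bigl(\frac{\log n}{\log w}\Bigr).
\end{align*}
Here the signed measure $\mu$ comes from \eqref{lambda}. It consists of a unit mass at $0$ and a density of size $O(1/\LL)$ on $[0,\LL/2]$. On the support of $V(Mn/X)$ we have $\log n=\log(X/M)+O_\eta(1)>\log M$. It follows that
\begin{align}\label{ratio}
\beta_I(n)=\bigl(\kappa_I+O_\eta(1/\LL)\bigr)\beta_I^0(n)
\end{align}
for some constant $\kappa_I\ll1$.

We apply Corollary \ref{cor} to $a_I*(b_I-\beta_I)$ and $a_I*(b_I^0-\beta_I^0)$ for every $I$. The sums of these functions over $x$ are negligible by \eqref{flat} with $t=0$. Hence, outside a set of $\lessapprox H^{1/(4k)}$ values of $N$, we have for all $I$
\begin{align}\label{transfer}
\Delta(a_I*b_I)=\Delta(a_I*\beta_I)+O(X\LL^{-10}),\qquad\Delta(a_I*b_I^0)=\Delta(a_I*\beta_I^0)+O(X\LL^{-10}).
\end{align}
In the second relation we replace $\tilde\rho_w$ by $\rho_w$, at negligible cost, and use \eqref{typeI} with $d=p\in I$ and $Z=X/M$. As $\sum_{w<p\leq z}1/p\ll\log(1/\eta)$, this gives
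\begin{align*}
\sum_I|\Delta(a_I*\beta_I^0)|\ll\eta\,\Sing(N)X/\LL.
\end{align*}
Since $\beta_I^0\geq0$, \eqref{ratio} implies
\begin{align*}
|\Delta(a_I*\beta_I)|\ll|\Delta(a_I*\beta_I^0)|+O_\eta\Bigl(\frac{\Sing(N)}{\LL}\sum_x(a_I*\beta_I^0)(x)\Bigr).
\end{align*}
The last term sums over $I$ to $O_\eta(\Sing(N)X/\LL^2)$. The first relation in \eqref{transfer} now completes the proof.
\end{proof}

\section{Proofs of Theorems \ref{MT} and \ref{MT2}}
For a $z$-rough integer $x=p_1\cdots p_j\in[\eta X,X]$ write $u_i=\log p_i/\LL$, so that
\begin{align*}
1-o(1)\leq u_1+\dots+u_j\leq1.
\end{align*}
We call $x$ \emph{borderline} if it is not squarefree, if some $u_i$ lies in $[1/6-\eta,1/6]$, or if a sum of one or two of the $u_i$ lies in $[1/2-2\eta,1/2]$.

For $z$-rough $d\leq X^{1/2}$, an upper bound sieve (Theorem 2.2 of \cite{HR}) with the primes up to $X^{1/7}$ gives
\begin{align*}
\sum_n\rho_z(n)V(dn/X)\bigl(\Lambda'(N-dn)+\Sing(N)\bigr)\ll\Sing(N)\frac{X}{d\LL}.
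\end{align*}
The reciprocals of the divisors $d$ that make a squarefree $x$ borderline sum to $O(\eta)$. Consequently
\begin{align}\label{border}
\sum_{x\text{ borderline}}V(x/X)\bigl(\Lambda'(N-x)+\Sing(N)\bigr)\ll\eta\,\Sing(N)\frac X\LL.
\end{align}
We fix a smooth $\xi:[0,\infty)\to[0,1]$ that equals $1$ up to $1/2-2\eta$ and vanishes beyond $1/2-\eta$.

\begin{lemma}[The minorant]\label{minorant}
Let $z=X^{1/6-\eta}$ and $\theta_0(s)=18\max(13/30-s,0)$. Let $\theta$ be smooth, vanish beyond $0.44$, and satisfy $\theta_0\leq\theta\leq\theta_0+\eta$. Define $\lambda$ by \eqref{lambda} with $\lambda_1=-\xi$ and $\lambda_2=\xi-\theta$, and put $\nu=\lambda*\rho_z$. Then $\nu$ is supported on $z$-rough numbers and is $O(1)$ on $[\eta X,X]$. For $x$ in this interval that are not borderline we have $\nu(x)\leq1_{x\text{ prime}}$. Moreover,
\begin{align}\label{numean}
\sum_x\nu(x)V(x/X)\geq\bigl(0.01-O(\eta)\bigr)\frac X\LL.
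\end{align}
\end{lemma}
\begin{proof}
The first two claims are clear. If $x$ is $z$-rough and not borderline, then all $u_i>1/6$, so $j\leq5$. We have
\begin{align*}
\nu(x)=\nu_0(x)-\sum_{i<l}\theta(u_i+u_l),\qquad\nu_0(x)=1-\sum_i\xi(u_i)+\sum_{i<l}\xi(u_i+u_l).
\end{align*}
Each value of $\xi$ here is $1$ or $0$, according as its argument is below or above $1/2$. If two complementary subsums both have at most two terms, then exactly one of them is below $1/2$. For $j=4$ all $u_i$ are below $1/2$, and for $j=5$ so are all sums of two. This gives
\begin{align*}
\nu_0(x)=\begin{cases}
1&\text{if }j=1,\\
-2&\text{if }j=3\text{ and all }u_i<1/2,\\
6&\text{if }j=5,\\
0&\text{otherwise.}
\end{cases}
\end{align*}
For $j=5$ the ten sums $u_i+u_l$ add up to at most $4$, so
\begin{align*}
\sum_{i<l}\theta(u_i+u_l)\geq18\Bigl(\frac{13}{3}-4\Bigr)=6.
\end{align*}
This proves the pointwise inequality.

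For \eqref{numean} we drop the positive contribution of $j=5$ to $\nu_0$. There are $O(\eta X/\LL)$ borderline integers. By the prime number theorem and Buchstab's asymptotic formula for rough numbers, the sum in \eqref{numean} is at least $(1-2I_1-I_2-O(\eta))X/\LL$, where
\begin{align*}
I_1&=\iint_{\substack{1/6<u_1<u_2<u_3<1/2\\ u_1+u_2+u_3=1}}\frac{du_1du_2}{u_1u_2u_3}=\int_{1/3}^{5/12}\frac{\log(u/(1-2u))}{u(1-u)}du+\int_{5/12}^{1/2}\frac{\log(5-6u)}{u(1-u)}du,\\
I_2&=\iint_{1/6<u_1<u_2}\theta_0(u_1+u_2)\frac{6\,\omega(6(1-u_1-u_2))}{u_1u_2}du_1du_2.
\end{align*}
The two single integrals are $0.1483\ldots$ and $0.2723\ldots$, so $I_1<0.422$. Since $\omega(u)\leq0.57$ for $u\geq2$, we have
\begin{align*}
I_2\leq108\cdot0.57\int_{1/3}^{13/30}\Bigl(\frac{13}{30}-s\Bigr)\frac{\log(6s-1)}{s}ds<108\cdot0.57\cdot0.00232<0.143.
\end{align*}
Thus $1-2I_1-I_2>0.01$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{MT}]
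We apply Proposition \ref{rough} with $k=3$ and the weights of Lemma \ref{minorant}. Together with \eqref{border}, it shows that all even $N\in[X-H,X]$, with $\lessapprox H^{1/12}$ exceptions, satisfy
\begin{align*}
\sum_pV(p/X)\Lambda'(N-p)&\geq\sum_x\nu(x)V(x/X)\Lambda'(N-x)-O\Bigl(\eta\,\Sing(N)\frac X\LL\Bigr)\\
&\geq\bigl(0.01-O(\eta)\bigr)\Sing(N)\frac X\LL.
\end{align*}
The implied constants are absolute, so we can fix an absolute $\eta$ for which the right side is positive. Every such $N$ is then a sum of two primes. After rescaling $\epsilon$, this proves \eqref{main} with $c=\eta^2/20$ and an absolute $C$.

For $H\leq X^c$, the bound \eqref{main} with $\epsilon'$ in place of $\epsilon$ implies \eqref{EH} as soon as $H^{11/12-\epsilon'}\geq\LL^{A+C}$. If $\epsilon'$ is small enough, this includes the stated range. For $X^c<H\leq X$ we count the integers up to $X^{c/2}$ trivially, cover the rest of $[X-H,X]$ by intervals of length $X^{c^2/2}$, and apply \eqref{main} to each of them.
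\end{proof}

\begin{proof}[Proof of Theorem \ref{MT2}]
Take $k=1$, $z=X^{1/3}$, $\lambda_1=-\xi$, and $\lambda_2=0$. A $z$-rough $x\in[\eta X,X]$ has at most two prime factors, so $\lambda*\rho_z$ is the indicator function of the primes on this interval, except at borderline integers. By Proposition \ref{rough}, \eqref{border}, and the prime number theorem,
\begin{align*}
\sum_x\Lambda'(x)V(x/X)\Lambda'(N-x)=(1+O(\eta))\Sing(N)N
\end{align*}
for all even $N\in[X-H,X]$ with $\lessapprox H^{1/4}$ exceptions. By the upper bound sieve, the representations in which one prime is at most $2\eta X$ have total weight $O(\eta\,\Sing(N)N)$. We may therefore remove $V$, and the theorem follows on taking $\eta$ to be a small multiple of $\delta$.
\end{proof}

\end{document}
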